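\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}\def\PP{{\mathbb P}}
\def\TT{{\mathbb T}}\def\GG{{\mathbb G}}\def\KK{{\mathbb K}}
\def\cX{{\mathcal X}}\def\cL{{\mathcal L}}\def\cJ{{\mathcal J}}\def\cV{{\mathcal V}}\def\cM{{\mathcal M}}
\def\bE{{\mathbf E}}\def\bL{{\mathbf L}}\def\bD{{\mathbf D}}\def\bJ{{\mathbf J}}
\def\ep{\epsilon}
\DeclareMathOperator{\Val}{Val}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Ding}{Ding}
\DeclareMathOperator{\gr}{gr}

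\begin{document}
\title{On the existence of coupled conic K\"ahler-Einstein metrics with real cone angles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

K-polystability characterizes the Fano manifolds that carry a K\"ahler-Einstein metric (\cite{CDS}, \cite{Ti15}, \cite{Ber}). Tian and Wang \cite{TW} extended the existence statement to cone singularities: {\it a log K-polystable log Fano manifold with rational cone angles has a conic K\"ahler-Einstein metric}. Liu, Xu and Zhuang \cite{LXZ}, building on \cite{BBJ}, \cite{LTW} and \cite{Li}, later treated all klt log Fano pairs with rational coefficients. In this paper the angles are real numbers, and the K\"ahler-Einstein equation is replaced by the coupled system of Hultgren and Witt Nystr\"om \cite{HWN}, of which it is the simplest case.

We first fix the terminology. A {\it log Fano pair} $(X,\Delta)$ is a complex projective klt pair of dimension $n$, with $\Delta$ an effective $\RR$-divisor and $-(K_X+\Delta)$ ample. It is {\it log smooth} if $X$ is smooth and $\Delta=\sum_a(1-\gamma_a)D_a$ has simple normal crossing support.

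\begin{defi}
On a log smooth pair, a conic K\"ahler metric with angle $2\pi\gamma_a$ along $D_a$ is a smooth K\"ahler metric on $X\setminus\bigcup D_a$ which, in coordinates where the components of $\Delta$ are $\{z_a=0\}$, $a\le d$, is uniformly equivalent to
$$\sqrt{-1}\sum_{a\le d}|z_a|^{2\gamma_a-2}\,dz_a\wedge d\bar z_a+\sqrt{-1}\sum_{a>d}dz_a\wedge d\bar z_a .$$
\end{defi}

A {\it decomposition} is a tuple of ample $\RR$-divisors $L_1,\dots,L_k$ with $\sum L_i\sim_\RR-(K_X+\Delta)$. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and normalize Ricci forms to represent the first Chern class.

\begin{defi}
A coupled K\"ahler-Einstein metric is a tuple of closed positive currents $\omega_i\in c_1(L_i)$ with bounded local potentials such that
$$\Ric(\omega_1)=\dots=\Ric(\omega_k)=\omega_1+\dots+\omega_k+[\Delta],$$
in the sense of the Monge-Amp\`ere system \eqref{MA}.
\end{defi}

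Hultgren and Witt Nystr\"om conjectured that, on a Fano manifold, K-polystability of a decomposition implies existence \cite[Conjecture 1.16]{HWN}. They degenerate all the $L_i$ on one total space. Hashimoto \cite{Ha} proposed to allow a different total space for each $L_i$, and defined the corresponding Ding invariant. We call a decomposition {\it polystable} if this invariant is nonnegative and vanishes only on products (Definition \ref{ps}).

The general existence theorems for this system have so far assumed {\it uniform} stability. Zhang \cite{Zh} assumed that the coupled stability threshold exceeds one. Fujita and Hashimoto \cite{FH} proved that existence is equivalent to reduced uniform Ding stability when $X$ is smooth, $\Delta=0$ and the $L_i$ are rational. For $k=1$ and real coefficients, the uniformly stable case falls under \cite{DZ}, and Liu and Zhou \cite{LZ} developed the algebraic theory of K-polystability. Since polystability is not an open condition on the coefficients, one cannot simply approximate them by rational numbers.

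We prove the following.

\begin{theo}\label{main}
Let $(X,\Delta)$ be a log Fano pair with real coefficients. Every polystable decomposition $(L_1,\dots,L_k)$ admits a coupled K\"ahler-Einstein metric. If $(X,\Delta)$ is log smooth, each $\omega_i$ is a conic K\"ahler metric with angle $2\pi\gamma_a$ along $D_a$.

If $\Delta$ and the $L_i$ are rational, polystability is also necessary.
\end{theo}

There is no assumption on the automorphism group. Necessity is not claimed for irrational data. For $k=1$ the proof works with the log CM weight used in \cite{TW}, and it removes rationality from the existence theorems of \cite{TW} and \cite{LXZ}.

\begin{cor}\label{real}
A log K-polystable log Fano pair with real coefficients admits a K\"ahler-Einstein metric. In the log smooth case this metric is conic, for arbitrary $\gamma_a\in(0,1)$.
\end{cor}

Theorem \ref{main} proves the conjecture of Hultgren and Witt Nystr\"om once different total spaces are allowed. This change cannot be avoided, because the conjecture as originally stated is false.

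\begin{theo}\label{counter}
Let $X$ be the blow-up of $\PP^3\times\PP^3$ along the diagonal. There is a rational decomposition of $-K_X$ which is K-polystable in the sense of \cite{HWN} and admits no coupled K\"ahler-Einstein metric.
\end{theo}

The proof of Theorem \ref{main} does not pass through uniform stability. It is based on the coupled version $\beta$ of the Fujita-Li invariant of a valuation. In Sections 2 and 3 we show that polystability gives $\beta\ge0$, and that a torus-invariant valuation with $\beta=0$ comes from the torus. This needs finite generation for all polarizations at once, which we obtain by applying \cite{LXZ} to a projective bundle over $X$. In Section 4 we show that a minimizing sequence of the Ding functional which diverges modulo the torus produces an invariant valuation with $\beta\le 0$. This valuation comes from the torus, and its flow moves the sequence back towards the origin, which is a contradiction. Theorem \ref{main} is proved in Section 5 and Theorem \ref{counter} in Section 6.

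\section{Basic estimates for valuations}

Fix a log resolution $\pi:Y\to X$ and write $K_Y+B=\pi^*(K_X+\Delta)$. Let $\Val$ be the set of real valuations of $\CC(X)/\CC$, including the trivial one, whose log discrepancy
$$A(v)=A_{X,\Delta}(v)=A_Y(v)-v(B)$$
is finite (see \cite{JM}). Every reduced normal crossing divisor $E$ on $Y$ satisfies $v(E)\le A_Y(v)$, and the coefficients of $B$ are less than $1$. Hence $C^{-1}A_Y\le A\le CA_Y$.

A {\it rational approximation} of $\Delta$ is a nearby $\QQ$-divisor $\Delta'$ with the same support and with $K_X+\Delta'$ $\QQ$-Cartier. These exist arbitrarily close to $\Delta$. They define log Fano pairs, and $A_{X,\Delta'}/A\to1$ uniformly as $\Delta'\to\Delta$. In particular $X$ is of Fano type.

For an ample $\QQ$-divisor $L$, put
$$\vol(L;v\ge x)=\lim_m\frac{n!}{m^n}\dim\{s\in H^0(mL):v(s)\ge mx\},$$
$$S_L(v)=\frac1{L^n}\int_0^\infty\vol(L;v\ge x)\,dx.$$
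Here and below $m$ is sufficiently divisible. An $m$-basis type divisor of $L$ is $\frac1{mN}\sum_{j=1}^N\{s_j=0\}$, where $(s_j)$ is a basis of $H^0(mL)$. The maximum of $v$ on such divisors is denoted by $S_{L,m}(v)$. It is attained by any basis adapted to the filtration defined by $v$. By \cite[Corollary 3.6]{BJ},
\begin{equation}\label{BJ}
S_{L,m}(v)\to S_L(v),\qquad S_{L,m}\le(1+\ep)S_L\ \text{ on }\Val\ \text{ for }m\ge m_0(L,\ep).
\end{equation}

We have $S_{cL}=cS_L$, and $L^nS_L\le L'^nS_{L'}$ whenever $L'-L$ is ample. Therefore $S_L$ extends continuously to ample $\RR$-divisors, and $S_{L'}/S_L\to1$ uniformly as $L'\to L$. For a decomposition we set
$$S=\sum_{i=1}^kS_{L_i},\qquad \beta=A-S .$$

Let $\TT\subset\Aut(X,\Delta)$ be a torus and $N_\RR$ its real cocharacter space. A regular function on a $\TT$-stable affine open set is a sum $f=\sum f_\alpha$ with $f_\alpha(gx)=\alpha(g)f_\alpha(x)$. Each $\xi\in N_\RR$ defines a valuation
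$$\wt_\xi(f)=\min\{\langle\alpha,\xi\rangle:f_\alpha\ne0\}.$$
Since $X$ is equivariantly birational to a product with $\TT$, these are exactly the $\TT$-invariant valuations that are trivial on $\CC(X)^\TT$.

A {\it complement} is an effective $\QQ$-divisor $\Theta$ with $(X,\Theta)$ log canonical and $K_X+\Theta\sim_\QQ0$. A prime divisor $F$ over $X$ is {\it admissible} if $A_{X,\Theta}(F)=0$ for some complement. Polystability will enter only through the following condition.

\vskip 0.1in
\noindent
$(P_\TT)$ Every $\TT$-invariant admissible divisor $F$ satisfies $\beta(F)\ge0$, with equality only if $\ord_F=\wt_\xi$ for some $\xi\in N_\RR$.
\vskip 0.1in

The next lemma uses a fixed point argument familiar from equivariant K-stability (compare \cite{Zhu} and \cite[Theorem 1.2]{FH}).

\begin{lem}\label{semi}
If $(P_\TT)$ holds, then $\beta\ge0$ on $\Val$.
\end{lem}
\begin{proof}
Suppose $\rho=A(w)/S(w)<1$ for some nontrivial $w$, and take $\ep$ with $(1+\ep)^4\rho<1$. Choose a rational approximation $\Delta'$ and a nearby rational decomposition $(L_i')$ of $-(K_X+\Delta')$. Write $A'=A_{X,\Delta'}$ and $S'_m=\sum S_{L_i',m}$. By \eqref{BJ} we can arrange that
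$$(1+\ep)^{-1}A\le A'\le(1+\ep)A,\qquad S_m'\le(1+\ep)S,\qquad S(w)\le(1+\ep)S'_m(w).$$

Let $V=(V^i_\bullet)$ be a tuple of complete flags in the spaces $H^0(mL_i')$, of dimensions $N_i$. Consider the formal product of base ideals
$$\mathfrak a(V)=\prod_{i}\prod_{j=1}^{N_i}\mathfrak b(V^i_j)^{1/(mN_i)}.$$
If the flags refine the filtrations of $w$, then $w(\mathfrak a(V))=S'_m(w)$. So the set of $V$ with $\lct(X,\Delta';\mathfrak a(V))\le(1+\ep)^2\rho$ is nonempty. It is $\TT$-stable, and it is closed by lower semicontinuity of the log canonical threshold. By Borel's theorem it contains a fixed point.

Choose eigenbases adapted to the fixed flags, and let $D$ be the sum of the $k$ resulting basis type divisors. Then $D$ is $\TT$-invariant, $D\sim_\QQ-(K_X+\Delta')$, and
$$c=\lct(X,\Delta';D)\le(1+\ep)^2\rho<1.$$
A $\TT$-invariant divisor $F$ on an equivariant log resolution computes $c$. Adding a general ample $\QQ$-divisor to $\Delta'+cD$ shows that $F$ is admissible. But
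$$A(F)\le(1+\ep)\,c\,\ord_F(D)\le(1+\ep)^4\rho\,S(F)<S(F),$$
contrary to $(P_\TT)$.
\end{proof}

\section{Complements and finite generation}

The aim of this section is to pass from divisors to arbitrary valuations.

\begin{theo}\label{alg}
If $(P_\TT)$ holds, every $\TT$-invariant $v\in\Val$ with $\beta(v)=0$ has the form $\wt_\xi$.
\end{theo}

We use three results on pairs with rational coefficients.

\vskip 0.1in
\noindent
(A) (\cite[Theorem 1.1]{Xu}) On a klt pair, the log canonical threshold of a graded sequence of ideals, if finite, is computed by a quasi-monomial valuation.

\vskip 0.1in
\noindent
(B) (\cite[Theorem 1.7]{Bir}) Given $n$ and a finite set $I\subset[0,1]\cap\QQ$, there is an integer $N$ with the following property. Let $Z$ be $\QQ$-factorial of Fano type and of dimension $n$, and let $B_Z$ have coefficients in $I\cup\{1-\frac1l:l\ge1\}$. If $B_Z\le\Theta$ for some complement $\Theta$, then $\Theta$ can be chosen with $N\Theta$ integral. (Birkar assumes that $-(K_Z+B_Z)$ is nef. One reduces to that case by running a minimal model program for this divisor, as in \cite{BLX}.)

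\vskip 0.1in
\noindent
(C) (\cite[Theorem 4.2]{LXZ}) Let $(Z,\Delta_Z)$ be log Fano, $(Z',E)$ a log smooth model over it, and $w$ a valuation which is monomial with respect to $E$. Let $\Theta\ge\Delta_Z$ be a complement with $A_{Z,\Theta}(w)=0$. Suppose the strict transform of $\Theta-\Delta_Z$ dominates an effective ample $\QQ$-divisor on $Z'$ containing no stratum of $E$. Then $\gr_w\bigoplus_mH^0(-md(K_Z+\Delta_Z))$ is finitely generated for sufficiently divisible $d$.
\vskip 0.1in

In the next three lemmas we assume that $\beta\ge0$ on $\Val$, and that $v$ is nontrivial with $\beta(v)=0$. The first two follow the strategy of \cite[Section 3]{LXZ}, with the compatible bases of \cite{AZ}. Their purpose is to transfer the information to a fixed rational pair, for which $v$ need not minimize any stability threshold.

\begin{lem}\label{almost}
There is a rational approximation $\Delta_0$ with the following property. For every effective Cartier divisor $D$ there is a rational $c>0$ such that, for every $\ep>0$, some complement $\Theta\ge\Delta_0+cD$ satisfies $A_{X,\Theta}(v)<\ep$.
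\end{lem}
\begin{proof}
Given $D$, fix a rational $s>0$ with $L_1-sD$ ample, and put $c(D)=s(L_1-sD)^n/(4L_1^n)$. Let $\delta\in(0,\frac12)$ be rational. Choose rational $L_i'$ close to $L_i$ with $L_i-L_i'$ ample, and then a large $m$, so that $S_m'=\sum S_{L_i',m}$ satisfies
$$S_m'\le(1+\delta)S\le(1+\delta)A,\qquad S'_m(v)\ge(1-\delta)S(v)=(1-\delta)A(v).$$
Let $D_i$ be a basis type divisor of $L_i'$ adapted to $v$. Two filtrations of a vector space have a common adapted basis, so the basis for $D_1$ may be chosen to contain a basis of $H^0(mL_1'-msD)$. For $L_1'$ close to $L_1$ and $m$ large this gives $D_1\ge2c(D)D$.

Put $G=(1+2\delta)^{-1}\sum D_i$. Then $G\ge c(D)D$, the pair $(X,\Delta+G)$ is klt and log Fano, and $A_{X,\Delta+G}(v)\le3\delta A(v)$.

Now fix an effective Cartier divisor $D_0$ containing the support of $\Delta$, and a rational approximation $\Delta_0\le\Delta+\frac14c(D_0)D_0$. Given $D$ and $\ep$, let $\bar G$ be the average of the divisors $G$ constructed for $D_0$ and for $D$, with $3\delta A(v)<\ep$. Take a rational approximation $\Delta'\ge\Delta-\frac14c(D_0)D_0$ so close to $\Delta$ that $(X,\Delta'+\bar G)$ is still log Fano and $A_{X,\Delta'+\bar G}(v)<\ep$. Then
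$$\Delta'+\bar G\ge\Delta_0+\tfrac12c(D)D.$$
Adding a general ample $\QQ$-divisor gives $\Theta$.
\end{proof}

\begin{lem}\label{place}
The valuation $v$ is quasi-monomial. For every effective Cartier divisor $D$ there are a rational $c>0$ and a complement $\Theta\ge\Delta_0+cD$ with $A_{X,\Theta}(v)=0$.
\end{lem}
\begin{proof}
Let $\mathfrak a_\bullet$ be the sequence of valuation ideals of $v$. By (A) there is a quasi-monomial $w$ with $w(\mathfrak a_\bullet)=1$ and $A_{X,\Delta_0}(w)\le A_{X,\Delta_0}(v)$. The first condition implies $w\ge v$ on effective $\QQ$-Cartier divisors. So for $D,c,\Theta$ as in Lemma \ref{almost},
$$0\le A_{X,\Theta}(w)\le A_{X,\Theta}(v)-c\,(w(D)-v(D)).$$
Letting $\ep\to0$ gives $w(D)=v(D)$ for all $D$. Hence $v=w$.

Choose a log smooth model $(Y',E)$ over $(X,\Delta_0)$ on which $v=v_\alpha$ is monomial at the generic point $\eta$ of a stratum, with weights $\alpha\in\RR_{>0}^r$ linearly independent over $\QQ$. Given $D$, decrease $c$ so that $\Delta_1=\Delta_0+cD$ defines a log Fano pair. Let $N$ be given by (B) for the coefficients of $\Delta_1$.

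Take complements $\Theta_l\ge\Delta_1$ with $A_{X,\Theta_l}(v)\to0$. The functions $f_l(\alpha')=A_{X,\Theta_l}(v_{\alpha'})$ are convex and homogeneous, and they lie between $0$ and a fixed linear function. So they have a common Lipschitz constant on a conical neighborhood of $\alpha$. By Diophantine approximation (\cite[Lemma 2.7]{LX}), $\alpha$ lies in a cone spanned by integral vectors $\alpha_1,\dots,\alpha_r$ at arbitrarily small distance from the ray $\RR_{>0}\alpha$. Choosing first these vectors and then $l$, we get $f_l(\alpha_j)<\frac1{N+1}$ for all $j$. Each $v_{\alpha_j}$ is a positive integer multiple of some $\ord_{F_j}$, so $A_{X,\Theta_l}(F_j)<\frac1{N+1}$.

Apply \cite[Corollary 1.4.3]{BCHM} to the log Fano pair $(X,(1-\delta)\Theta_l+\delta\Delta_1)$ with $\delta$ small. It gives a $\QQ$-factorial model $Z\to X$ of Fano type which contains all the $F_j$ and has no other exceptional divisors. Let $B_Z$ be the coefficientwise maximum of the strict transform of $\Delta_1$ and the divisors $\frac N{N+1}F_j$. It is bounded above by the crepant pullback of $\Theta_l$.

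By (B), $B_Z$ is bounded above by a complement whose coefficients are multiples of $\frac1N$. This complement contains each $F_j$ with coefficient $1$. Its pushforward $\Theta\ge\Delta_1$ has $A_{X,\Theta}(v_{\alpha_j})=0$ for all $j$, and convexity gives $A_{X,\Theta}(v)=0$.
\end{proof}

Choose very ample divisors $H_1,\dots,H_q$, $q\ge2$, whose cone contains all the $L_i$, such that
$$-(K_X+\Delta_0)\sim_\QQ\sum b_jH_j,\qquad b_j\in(0,1)\cap\QQ .$$
To arrange the last condition, take $b_1,\dots,b_{q-1}$ small and let $H_q$ be a large multiple of the remainder. For $d\ge1$ let $R^{(d)}$ be the direct sum of the spaces $H^0(X,\sum m_jH_j)$ with $m_j\ge0$ and $d\mid\sum m_j$. Related finite generation results for multi-section rings are obtained by a different method in \cite{Ch}.

\begin{lem}\label{fg}
The algebra $\gr_vR^{(d)}$ is finitely generated for some $d$.
\end{lem}
\begin{proof}
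Let $P$ be a general very ample divisor on $Y'$. Apply Lemma \ref{place} to a Cartier divisor $D$ dominating the image of $P$. The strict transform of $\Theta-\Delta_0$ then dominates $cP$.

Let $p:Z=\PP(\bigoplus\mathcal O(H_j))\to X$, with tautological class $\zeta$ and coordinate hyperplanes $B_j\sim\zeta-p^*H_j$. We have $K_Z+\sum B_j\sim p^*K_X$. Put
$$\Delta_Z=p^*\Delta_0+\sum(1-b_j)B_j,\qquad\Theta_Z=p^*\Theta+\sum B_j .$$
Locally over $X$ these are product pairs, so $(Z,\Delta_Z)$ is klt and $\Theta_Z$ is a complement. Moreover
$$-(K_Z+\Delta_Z)\sim_\QQ\Big(\sum b_j\Big)\zeta$$
is ample, and the section ring of $d\zeta$ is $R^{(d)}$.

On $Z'=Z\times_XY'$, let $w$ be the monomial valuation with weights $\alpha$ along the preimage of $E$. Then $A_{Z,\Theta_Z}(w)=A_{X,\Theta}(v)=0$. The strict transform of $\Theta_Z-\Delta_Z$ dominates $c\,p^*P+\delta B_1$, which is ample for small $\delta>0$ and contains no stratum of the preimage of $E$. By (C), $\gr_wR^{(d)}$ is finitely generated. Finally, $w$ is invariant under the torus acting on the fibers of $p$, and it agrees with $v$ on each summand of $R^{(d)}$. Thus $\gr_wR^{(d)}=\gr_vR^{(d)}$.
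\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
We may assume $v$ nontrivial. By Lemma \ref{semi} the preceding lemmas apply. We perturb $v=v_\alpha$ as in \cite{LX}. Linearize the $H_j$ for $\TT$. Since $v$ is invariant, there are multihomogeneous $\TT$-eigensections $f_1,\dots,f_M$ whose initial forms generate $\gr_vR^{(d)}$. In each summand of $R^{(d)}$ choose a basis of monomials in the $f_a$ whose initial forms are linearly independent.

The weights $\alpha$ are independent over $\QQ$. Hence the initial form of $f_a$ in $\kappa(\eta)[y_1,\dots,y_r]$ is a single term, where the $y_j$ are local equations of $E$. This term remains the initial form for $v_{\alpha'}$ when $\alpha'$ lies in a neighborhood $\Omega$ of $\alpha$. The same is then true of every monomial in the $f_a$. So for $\alpha'\in\Omega$ all the chosen bases are adapted to $v_{\alpha'}$, and the values of $v_{\alpha'}$ on them are linear in $\alpha'$.

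It follows that $v_{\alpha'}$ is $\TT$-invariant. It also follows that $S_L(v_{\alpha'})$ is linear on $\Omega$ for every rational $L$ in the cone of the $H_j$, and by continuity for $L=L_i$. The functions $A(v_{\alpha'})$ and $A_{X,\Theta}(v_{\alpha'})$ are linear on the cones of a rational fan, so after shrinking $\Omega$ they are linear too.

Thus $\beta$ and $A_{X,\Theta}$ are linear and nonnegative on $\Omega$, and they vanish at $\alpha$. They therefore vanish on $\Omega$. For rational $\alpha'\in\Omega$, condition $(P_\TT)$ now shows that $v_{\alpha'}$ is trivial on $\CC(X)^\TT$. Letting $\alpha'\to\alpha$, the same holds for $v$.
\end{proof}

\section{Compactness of minimizing sequences}

In this section we prove an analytic criterion. Theorem \ref{main} uses the case of a torus, and Theorem \ref{counter} uses a semisimple group.

\begin{theo}\label{ana}
Let $\GG\subset\Aut(X,\Delta)$ be connected and reductive, and let $\TT$ be the identity component of its center. Suppose that every $\GG$-invariant $v\in\Val$ satisfies $\beta(v)\ge0$, with equality only if $v=\wt_\xi$ for some $\xi\in N_\RR$. Then there is a coupled K\"ahler-Einstein metric.
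\end{theo}

The use of destabilizing rays comes from \cite{BBJ}, and their analysis by Legendre transforms from \cite{DZ}. Normalizing a sequence modulo a torus is as in \cite{Li}.

Let $\KK\subset\GG$ be a maximal compact subgroup, and take $Y$ to be $\GG$-equivariant. Represent $\pi^*L_i$ by a positive combination $\theta_i$ of pulled back $\KK$-invariant Fubini-Study forms. Put $\theta=\sum\theta_i$ and $V_i=L_i^n$. Let $\mu$ be the probability measure on $Y$ with Ricci current $\theta+[B]$. It is $\KK$-invariant and has an $L^p$ density for some $p>1$.

For a tuple $\varphi=(\varphi_i)$ of $\theta_i$-psh functions of finite energy, write $\Phi=\sum\varphi_i$ and
$$\bL(\varphi)=-\log\int_Ye^{-\Phi}d\mu,\qquad\mu_\varphi=e^{-\Phi+\bL(\varphi)}\mu .$$
The coupled K\"ahler-Einstein system is
\begin{equation}\label{MA}
V_i^{-1}(\theta_i+dd^c\varphi_i)^n=\mu_\varphi,\qquad i=1,\dots,k.
\end{equation}
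Let $\bE_i$ be the Monge-Amp\`ere energy of $\theta_i$, normalized by $\bE_i(c)=c$ for constants. Put
$$\bD(\varphi)=\bL(\varphi)-\sum\bE_i(\varphi_i),\qquad\bJ(\varphi)=\sum\big(\sup\varphi_i-\bE_i(\varphi_i)\big)\ge0 .$$
Both are unchanged when constants are added to the $\varphi_i$.

A path $u_t$ of $\theta_i$-psh functions is a {\it subgeodesic} if $(y,z)\mapsto u_{{\rm Re}\,z}(y)$ is $\theta_i$-psh. We recall four standard facts.

\vskip 0.1in
\noindent
i) $\bE_i$ is upper semicontinuous in $L^1$, and the sets $\{\sup\varphi_i=0,\ \bE_i\ge-C\}$ are compact. Their elements have zero Lelong numbers, so $\bL$ is continuous on products of such sets (\cite{BBGZ}, \cite{BBEGZ}, \cite{DK}).

\vskip 0.1in
\noindent
ii) Two bounded $\theta_i$-psh functions are joined by a geodesic, the upper envelope of the subgeodesics lying below them at the endpoints. It is Lipschitz in $t$. The energy $\bE_i$ is affine along geodesics and convex along subgeodesics (\cite{DDL}).

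\vskip 0.1in
\noindent
iii) $\bL$ is convex along tuples of bounded subgeodesics. This is the positivity of direct images (\cite{BP}, \cite[Theorem 21.1]{HPS}) for the line bundle $-K_Y-\lfloor B\rfloor$ with curvature $\theta+dd^c\Phi+[B-\lfloor B\rfloor]$. Its adjoint bundle has a one-dimensional space of sections, because $-\lfloor B\rfloor$ is effective and exceptional. No rationality is involved.

\vskip 0.1in
\noindent
iv) A minimizer of $\bD$ among $\KK$-invariant tuples is a bounded solution of \eqref{MA}. Indeed, differentiability of the energy of psh envelopes (\cite{BBGZ}) shows that the two sides of \eqref{MA} agree on invariant continuous functions, and both sides are invariant. The right side has $L^p$ density for some $p>1$, so the $\varphi_i$ are bounded by \cite{EGZ}.
\vskip 0.1in

Next we evaluate valuations on a quasi-psh function $\psi$, following \cite{BFJ}. For divisorial $v$, let $v(\psi)$ be the generic Lelong number, normalized by $v(\log|f|^2)=v(f)$. Demailly's approximation by multiplier ideals gives
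\begin{equation}\label{dem}
v(\cJ(m\psi))\le m\,v(\psi)\le v(\cJ(m\psi))+A_Y(v).
\end{equation}
A bound by $CA_Y(v)$ for a linear combination of the values of $v$ on finitely many ideals extends from divisorial valuations to $\Val$, by retraction to a common log resolution (\cite{JM}). Consequently $v(\psi)=\lim\frac1mv(\cJ(m\psi))$ exists for all $v\in\Val$ and satisfies \eqref{dem}. It is additive, positively homogeneous and nonincreasing in $\psi$.

The set $\cV=\{v:A(v)\le1\}$ is compact for pointwise convergence, since $A$ is lower semicontinuous and $|v(f)|\le C_fA(v)$. Let $\cV^\GG$ be the closed subset of invariant valuations.

\begin{lem}\label{val}
Let $\psi$ be quasi-psh and $\KK$-invariant. Then $v(\psi)$ attains a maximum on $\cV^\GG$. If $e^{-\psi}\notin L^1(\mu)$, the maximum is at least $1$.
\end{lem}
\begin{proof}
By \eqref{dem}, $v(\psi)$ is the uniform limit on $\cV$ of the continuous functions $\frac1mv(\cJ(m\psi))$. The ideals $\cJ(m\psi)$ are $\KK$-invariant, hence $\GG$-invariant. Equivariant log resolution shows that each of these functions has the same maximum on $\cV^\GG$ as on $\cV$, and so does their limit. Now apply the valuative criterion of integrability \cite[Theorem 2.3]{DZ}:
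$$\sup\{c:e^{-c\psi}\in L^1(\mu)\}=\inf_F\frac{A(F)}{\ord_F(\psi)}.\qedhere$$
\end{proof}

By a {\it ray} we mean a tuple of $\KK$-invariant subgeodesics $(u_{i,t})_{t>0}$ with
$$-C\le\sup u_{i,t}\le0,\qquad\bE_i(u_{i,t})\ge-Ct.$$
Then $u_{i,t}$ is convex and nonincreasing in $t$, and tends to $0$ in $L^1$ as $t\to0$. Write $U_t=\sum u_{i,t}$ and $e_i=\lim_{t\to\infty}\bE_i(u_{i,t})/t$. For $\tau<0$ put
$$\hat u_{i,\tau}=\inf_{t>0}(u_{i,t}-t\tau),\qquad\hat U_\tau=\inf_{t>0}(U_t-t\tau).$$
By Kiselman's principle these functions are $\theta_i$-psh and $\theta$-psh respectively. They are nonpositive and not identically $-\infty$. They are concave and nonincreasing in $\tau$, and they increase to $0$ almost everywhere as $\tau\to-\infty$. We have
\begin{equation}\label{slope}
e_i\le\int_{-\infty}^0\Big(\frac1{V_i}\int_Y(\theta_i+dd^c\hat u_{i,\tau})^n-1\Big)d\tau,
\end{equation}
with non-pluripolar products. For geodesic rays this is an equality \cite[Theorem 3.9]{DZ}. In general one replaces $\hat u_{i,\tau}$ by the envelope of its singularity type. This preserves the masses and yields a geodesic ray lying above $u_{i,t}$ (\cite[Section 3]{DZ}).

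The supporting line argument in the next proof is an analytic form of one used for filtrations in \cite{XZ}.

\begin{prop}\label{ray}
Suppose that a ray satisfies $\bL(u_t)\le\ell t$ for some $\ell<0$. Then there is a nontrivial $\GG$-invariant $v\in\Val$ such that
\begin{equation}\label{line}
v(\hat U_\tau)\ge A(v)+\tau-\ell\quad\text{for all }\tau<0,
\end{equation}
and $\beta(v)\le\ell-\sum e_i$.
\end{prop}
\begin{proof}
Since $U_t\ge\hat U_\tau+t\tau$, the function $e^{-\hat U_\tau}$ is not $\mu$-integrable for $\ell<\tau<0$. The function $\tau\mapsto\max_{\cV^\GG}v(\hat U_\tau)$ is finite and convex, hence continuous. By Lemma \ref{val} it is at least $1$ at $\tau=\ell$. So some nontrivial invariant $v$ has $v(\hat U_\ell)\ge A(v)>0$.

By semicontinuity of singularity exponents \cite{DK}, $\cJ(m\hat U_\tau)$ is trivial for fixed $m$ and very negative $\tau$. Thus $v(\hat U_\tau)\to0$ as $\tau\to-\infty$, by \eqref{dem}. A supporting line at $\ell$ of the convex function $v(\hat U_\tau)$ therefore has positive slope. Rescaling $v$ to make this slope $1$ gives \eqref{line}.

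Put $b_i=\inf_{\tau<0}(v(\hat u_{i,\tau})-\tau)\ge0$. From $\sum\hat u_{i,\tau_i}\le\hat U_{\tau_1+\dots+\tau_k}$ and \eqref{line} we get
\begin{equation}\label{sumb}
\sum b_i\ge A(v)-\ell .
\end{equation}

Let $L'$ be rational with $L'-L_i$ ample, and let $\psi=\hat u_{i,\tau}$ with $-b_i<\tau<0$. Adding a semipositive form to $\theta_i$ gives a form $\theta'\in c_1(\pi^*L')$. By \cite[Theorem 1.1]{DX} and monotonicity of masses,
$$\int_Y(\theta_i+dd^c\psi)^n\le\int_Y(\theta'+dd^c\psi)^n\le\lim_m\frac{n!}{m^n}h^0\big(Y,m\pi^*L'\otimes\cJ(m\psi)\big).$$
By \eqref{dem}, the sections on the right satisfy $v(s)\ge m(\tau+b_i)-A_Y(v)$. So the limit is at most $\vol(L';v\ge x)$ for every $x<\tau+b_i$.

Discard the range $\tau<-b_i$ in \eqref{slope}, where the integrand is nonpositive. This gives $e_i\le-b_i+V_i^{-1}L'^nS_{L'}(v)$. Letting $L'\to L_i$, we obtain $e_i\le S_{L_i}(v)-b_i$. Now sum over $i$ and use \eqref{sumb}.
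\end{proof}

For $g\in\TT$ write $g^*\theta_i=\theta_i+dd^ch_{i,g}$ and $(g\cdot\varphi)_i=\varphi_i\circ g+h_{i,g}$. This defines an action on $\KK$-invariant tuples modulo constants, and $\mu_{g\cdot\varphi}=g^*\mu_\varphi$. For $\xi\in N_\RR$, define $g_t\in\TT$ by $\alpha(g_t)=e^{-t\langle\alpha,\xi\rangle/2}$ for all characters $\alpha$.

\begin{lem}\label{inv}
Under the assumptions of Theorem \ref{ana}, $\bD$ is $\TT$-invariant.
\end{lem}
\begin{proof}
By the cocycle property of the energy and a change of variables, $\chi(g)=\bD(g\cdot\varphi)-\bD(\varphi)$ does not depend on $\varphi$. It is a continuous homomorphism $\TT\to\RR$. If it is nonzero, choose $\xi$ with $\chi(g_1)<0$.

We can take $u_{i,t}=h_{i,g_t}$ to be a positive combination of functions
$$\log\frac{\sum_ae^{-t\lambda_a}|s_a|^2}{\sum_a|s_a|^2},\qquad\min_a\lambda_a=0,$$
where $(s_a)$ is an orthonormal eigenbasis defining a Fubini-Study form. This is a ray with $\bE_i(u_{i,t})=e_it$ and $\bL(u_t)=\ell t$, where $\ell=\chi(g_1)+\sum e_i<0$. Proposition \ref{ray} gives an invariant $v$ with $\beta(v)\le\chi(g_1)<0$, a contradiction.
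\end{proof}

\begin{lem}\label{flow}
Let $v=\wt_\xi$ with $\xi\ne0$. There is a closed coordinate polydisc $W\subset Y$ with the following properties for $t\ge0$.

\noindent
1) $g_t^*\mu\ge C^{-1}e^{-tA(v)}\mu$ on $W$.

\noindent
2) If a ray satisfies \eqref{line} for this $v$ with $\ell=-1$, then
$$\sup_{g_tW}U_t\le-\big(A(v)+\tfrac12\big)t+C.$$
\end{lem}
\begin{proof}
Let $y_\infty=\lim_{t\to\infty}g_ty$ for a general $y\in Y$. It is fixed by the smallest subtorus whose real cocharacter space contains $\xi$. On an affine neighborhood stable under this subtorus, choose eigenfunctions $z_1,\dots,z_n$ which are coordinates at $y_\infty$, with $B=\sum c_a\{z_a=0\}$ near that point. Then $z_a\circ g_t=e^{-tw_a/2}z_a$. We have $w_a\ge0$, because $y$ lies in the open Bia\l ynicki-Birula cell. The valuation $v$ is monomial with weights $w_a$, and $A(v)=\sum(1-c_a)w_a$. Let $W$ be a small closed polydisc centered at $y_\infty$. The density of $\mu$ on $W$ is comparable to $\prod|z_a|^{-2c_a}$, which gives 1).

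A regular function $f$ satisfies $\sup_{g_tW}|f|^2\le C_fe^{-tv(f)}$. For a quasi-psh $\psi$, Demailly's inequality gives $\psi\le\frac1m\log\sum|f_j|^2+C_m$ on $W$, where the $f_j$ generate $\cJ(m\psi)$. Taking $m$ large, we get
\begin{equation}\label{decay}
\sup_{g_tW}\psi\le-\big(v(\psi)-\tfrac14\big)t+C_\psi .
\end{equation}
Choose a partition $-A(v)-1=\tau_0<\dots<\tau_N=0$ of mesh at most $\frac14$. Since $U_t=\sup_{\tau<0}(\hat U_\tau+t\tau)$,
$$U_t\le\max\Big\{t\tau_0,\ \max_{l<N}\,(\hat U_{\tau_l}+t\tau_{l+1})\Big\}.$$
Applying \eqref{decay} and \eqref{line} to the finitely many functions $\hat U_{\tau_l}$ gives 2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ana}]
Let $\varphi^j$ be a minimizing sequence for $\bD$ among $\KK$-invariant tuples, with $\bD(\varphi^j)\le\bD(0)=0$. The infimum is allowed to be $-\infty$. By truncation we may take the $\varphi^j_i$ bounded. By Lemma \ref{inv} we may also assume
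\begin{equation}\label{norm}
\sup\varphi^j_i=0,\qquad\bJ(\varphi^j)\le\bJ(g\cdot\varphi^j)+1\quad\text{for all }g\in\TT .
\end{equation}
If $t_j=\bJ(\varphi^j)$ has a bounded subsequence, then i) and iv) finish the proof. Suppose that $t_j\to\infty$.

Let $u^j_{i,t}$, $0\le t\le t_j$, be the geodesic from $0$ to $\varphi_i^j$. The constant path $\varphi^j_i$ is a competitor in the envelope, so $\varphi_i^j\le u^j_{i,t}\le0$. Hence $\sup u^j_{i,t}=0$, and $u^j_{i,t}$ is nonincreasing in $t$. By ii) and iii),
$$\sum\bE_i(u^j_{i,t})=-t,\qquad\bL(u^j_t)\le-t .$$
The integrals of $u^j_{i,t}$ against a volume form are uniformly bounded and convex in $t$. Together with monotonicity, this makes the paths locally equi-Lipschitz in $L^1$ on $(0,\infty)$. So a subsequence converges, for every $t>0$, to a tuple of subgeodesics $u_t$. By i), it is a ray with $\sum e_i\ge-1$ and $\bL(u_t)\le-t$.

Proposition \ref{ray} with $\ell=-1$ gives a nontrivial invariant $v$ with $\beta(v)\le0$. By assumption $v=\wt_\xi$. Let $W$ be as in Lemma \ref{flow}. By compactness of normalized psh functions, $\sum\sup_Y\varphi_i\le\sup_W\Phi+C$ for every tuple $\varphi$. Therefore
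$$\bJ(\varphi)-\bD(\varphi)=\sum\sup\varphi_i-\bL(\varphi)\le C+\sup_W\log\frac\mu{\mu_\varphi}.$$
Apply this to $g_t\cdot\varphi^j$. Lemma \ref{inv} and part 1) of Lemma \ref{flow} give
$$\bJ(g_t\cdot\varphi^j)-\bD(\varphi^j)\le C+tA(v)+\sup_{g_tW}\Phi^j-\bL(\varphi^j).$$
Here $-\bL(\varphi^j)=\bJ(\varphi^j)-\bD(\varphi^j)$ and $\Phi^j\le U^j_t$. So \eqref{norm} yields
$$-1\le C+tA(v)+\sup_{g_tW}U^j_t,$$
with $C$ independent of $j$ and $t$. Fix $t$ and let $j\to\infty$. Hartogs' lemma and part 2) of Lemma \ref{flow} give $-1\le C-t/2$. This is false for large $t$.
\end{proof}

\section{Existence of coupled conic K\"ahler-Einstein metrics}

We now define polystability and prove Theorem \ref{main}. We use the formalism of \cite{BHJ}.

A {\it test configuration} $(\cX,\cL)$ for an ample $\RR$-divisor $L$ consists of a normal variety $\cX$ and a relatively ample $\RR$-divisor $\cL$. The variety $\cX$ is projective and $\CC^*$-equivariant over $\CC$, and is identified with $X\times\CC^*$ over $\CC^*$. The divisor $\cL$ is the closure of $L\times\CC^*$ plus a divisor supported on $\cX_0$. We call $\cX$ a {\it product} if it is induced by a one-parameter subgroup of $\Aut(X,\Delta)$. Bars denote the natural compactification over $\PP^1$, and
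$$e(\cL)=\frac{\bar\cL^{n+1}}{(n+1)L^n}.$$

Let $v=c\ord_F$ with $c\in\QQ_{\ge0}$. Its Gauss extension is the valuation $\sum f_lz^l\mapsto\min(v(f_l)+l)$. Let $\phi_\cL(v)$ be its value on the difference of the pullbacks of $\cL$ and $L\times\CC$ to a common model. Every component $C$ of $\cX_0$ gives, up to scaling, the Gauss extension of a valuation $v_C$.

\begin{defi}\label{ps}
The Ding invariant of a tuple of test configurations $(\cX_i,\cL_i)$ for the $L_i$ is
$$\Ding=\min_v\Big(A(v)+\sum_i\phi_{\cL_i}(v)\Big)-\sum_ie(\cL_i).$$
The decomposition is polystable if $\Ding\ge0$ for all tuples, with equality only if the $\cX_i$ are all the same product. For $k=1$ we also have the log CM weight
$$w(\cX,\cL)=\frac{n\bar\cL^{n+1}+(n+1)\bar\cL^n\cdot(K_{\bar\cX/\PP^1}+\bar{\mathcal D})}{(n+1)L^n},$$
where $\mathcal D$ is the closure of $\Delta\times\CC^*$. The pair is log K-polystable if $w\ge0$, with equality only for products. When $\Delta$ and the $L_i$ are rational, only rational $\cL_i$ are considered.
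\end{defi}

The minimum is attained on any common log resolution. The next lemma is standard for rational $L$ (\cite{BHJ}, \cite{Fu}, \cite{BLX}).

\begin{lem}\label{rees}
Let $F$ be admissible and $L$ an ample $\RR$-divisor. There is a test configuration $(\cX,\cL)$ whose central fiber is integral with valuation $\ord_F$, such that $\phi_\cL(\ord_F)=0$ and $e(\cL)=S_L(F)$. It is rational if $L$ is.
\end{lem}
\begin{proof}
Let $\Theta$ be a complement with $A_{X,\Theta}(F)=0$, and $\Delta'$ a rational approximation. For small rational $\delta>0$, the boundary
$$((1-\delta)\Theta+\delta\Delta')\times\CC+(1-\delta)(X\times\{0\})$$
makes $X\times\CC$ klt and log Fano over $\CC$. The Gauss extension of $\ord_F$ has log discrepancy less than $1$ for it. By \cite{BCHM} this divisor alone can be extracted on a $\QQ$-factorial model $\mathcal Y$ of Fano type over $\CC$.

Let $X'$ be the strict transform of $X\times\{0\}$. For large $c$, let $(\cX,\cL)$ be the ample model over $\CC$ of $L_{\mathcal Y}+cX'$. If $L$ is rational, the section ring of this divisor is the Rees algebra
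$$\bigoplus_{m,l}z^{-l}\{s\in H^0(mL):\ord_Fs\ge l\}.$$
So $\cX_0$ is integral with valuation $\ord_F$, the divisor $\cL$ is the closure of $L\times\CC^*$, and $e(\cL)=S_L(F)$.

Ample models on $\mathcal Y$ are constant on the relative interiors of the cones of a finite rational fan \cite{BCHM}. So a real $L$ is a limit of rational divisors with the same model $\cX$, and the assertions follow by continuity.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{main} and Corollary \ref{real}]
Let $\TT$ be a maximal torus of the linear algebraic group $\Aut^0(X,\Delta)$. We verify $(P_\TT)$. Let $F$ be invariant and admissible, and apply Lemma \ref{rees} to each $L_i$. Taking $v=\ord_F$ in Definition \ref{ps} gives $\Ding\le\beta(F)$. If $k=1$, then
$$K_{\bar\cX/\PP^1}+\bar{\mathcal D}+\bar\cL\sim_\RR A(F)\cX_0,$$
so $w(\cX,\cL)=\beta(F)$.

Under either hypothesis we conclude that $\beta(F)\ge0$, and that equality makes $\cX_1$ a product. In that case $\ord_F=\wt_\lambda$ for a one-parameter subgroup $\lambda$ of $\Aut(X,\Delta)$. The stabilizer of $\ord_F$ is a closed subgroup which contains $\lambda$ and has $\TT$ as a maximal torus. Conjugating inside the stabilizer moves $\lambda$ into $\TT$ without changing $\wt_\lambda$. This proves $(P_\TT)$.

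By Lemma \ref{semi} and Theorem \ref{alg}, Theorem \ref{ana} applies with $\GG=\TT$.
\end{proof}

The regularity statement comes from the estimate of Guenancia and P\u aun.

\begin{lem}
If $(X,\Delta)$ is log smooth, a bounded solution of \eqref{MA} consists of conic K\"ahler metrics.
\end{lem}
\begin{proof}
Take $Y=X$ and write $\mu=\prod|s_a|^{2\gamma_a-2}dV$. In \cite[Proposition 2.1 and Sections 3--5]{GP}, K\"ahler metrics $\omega_\ep\in[\theta_i]$ converging to a conic metric are constructed, for real $\gamma_a$, with the following property. Suppose that
$$(\theta_i+dd^cu)^n=e^{-f}\prod(|s_a|^2+\ep^2)^{\gamma_a-1}dV,$$
where $f$ is smooth, $|u|+|f|\le C_0$ and $dd^cf\ge-C_0\theta_i$. Then $C^{-1}\omega_\ep\le\theta_i+dd^cu\le C\omega_\ep$, where $C$ depends on $C_0$ but not on $\ep$ or $f$.

Take for $f$ smooth $\theta$-psh functions decreasing to $\Phi$, plus normalizing constants, and solve the equation by Yau's theorem. By Ko\l odziej's estimate and uniqueness, the normalized solutions are uniformly bounded and converge to $\varphi_i$ up to a constant. So each $\omega_i$ is equivalent to the model metric.

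Off $\bigcup D_a$, all the $\varphi_j$ now have locally bounded Laplacian, so the right side of \eqref{MA} is H\"older continuous there. By \cite{Wa} the $\varphi_i$ are locally $C^{2,\alpha}$, and bootstrapping gives smoothness.
\end{proof}

It remains to prove necessity. This is Berman's argument \cite{Ber}, which was adapted to Fano manifolds in the coupled case in \cite{HWN} and \cite{Ha}.

\begin{prop}\label{conv}
If $\Delta$ and the $L_i$ are rational and \eqref{MA} has a bounded solution $\varphi$, then the decomposition is polystable.
\end{prop}
\begin{proof}
Given $(\cX_i,\cL_i)$, let $\cX$ be the normalized closure of the diagonal $X\times\CC^*$ in the fiber product of the $\cX_i$. The divisor $\cL=\sum\cL_i$ is relatively ample on $\cX$.

Let $u_{i,t}$, with $t=-\log|z|^2$, be the geodesic ray from $\varphi_i$ which defines a locally bounded metric on $\cL_i$. Then $U_t$ defines a locally bounded psh metric on $\cL$. By \cite{Ber}, $\bE_i(u_{i,t})$ is affine with slope $e(\cL_i)$, and $\bL(u_t)$ has slope $\min(A+\phi_\cL)$ at infinity. So $\bD(u_t)$ is convex with slope $\Ding$ at infinity.

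Concavity of $\bE_i$, equation \eqref{MA} and $|u_{i,t}-\varphi_i|\le Ct$ give $\bD(u_t)\ge\bD(\varphi)-O(t^2)$ near $t=0$. Hence $\Ding\ge0$, and in the case of equality $\bL(u_t)$ is affine.

In that case Berndtsson's theorem, in the form of \cite[Appendix C]{BBEGZ}, applies. It says that $\theta+dd^cU_t$ is obtained from $\theta+dd^c\Phi$ by the flow of a holomorphic vector field preserving $\Delta$, whose flow in imaginary time preserves $\theta+dd^c\Phi$. This field acts on $H^0(-m(K_X+\Delta))$ diagonalizably with real weights.

Since $\cX$ is normal, $z^{-l}s$ is a section of $m\cL$ exactly when $\sup|s|^2e^{-mU_t}=O(e^{-lt})$. So the filtration of $(\cX,\cL)$ is a shift of the weight filtration of the field, and $\cX$ is a product. The pullback of each $\cL_i$ to $\cX$ is then relatively ample, so $\cX\to\cX_i$ is an isomorphism.
\end{proof}

This completes the proofs of Theorem \ref{main} and Corollary \ref{real}.

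\section{A K-polystable decomposition without coupled metrics}

In this section $\Delta=0$ and all data are rational. In \cite{HWN}, a test configuration is a tuple $(\cX,\cL_i)$ with {\it one} total space, on which every $\cL_i$ is relatively ample. With $\cL=\sum\cL_i$, its Donaldson-Futaki invariant is
$${\rm DF}=\frac{(K_{\bar\cX/\PP^1}+\bar\cL)\cdot\bar\cL^n}{(-K_X)^n}-\sum e(\cL_i).$$
K-polystability means that ${\rm DF}\ge0$, with equality exactly for products. The difference ${\rm DF}-\Ding$ is the same as for the single test configuration $(\cX,\cL)$, so it is nonnegative by \cite{Ber}.

We need an elementary case of the comparison of filtrations with valuations (compare \cite{BHJ}, \cite{LXZ}).

\begin{lem}\label{irr}
If $\phi_\cL(v)=0$, then $e(\cL)\le S_L(v)$. If equality holds, then $\cX_0$ has a single component $C$, and $v_C=v$.
\end{lem}
\begin{proof}
For $s\in H^0(mL)$ put $\chi_C(s)=v_C(s)+m\phi_\cL(v_C)$ and $\chi=\min_C\chi_C$. Then $z^{-l}s$ is a section of $m\cL$ exactly when $\chi(s)\ge l$. Also, $e(\cL)$ is the limit of the averages of $\chi/m$ over adapted bases \cite{BHJ}. Since $\phi_\cL(v)=0$ we have $\chi\le v$, which gives the inequality.

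Suppose $\chi_C(s)=v(s)-a$ for some $C$, $s$ and $a>0$. For a small rational $\delta>0$ and large divisible $p$, we have $v-\chi\ge pa/2$ on the nonzero elements of $s^pH^0(\delta pL)$. Take a basis of $H^0((m+\delta)pL)$ adapted to both $\chi$ and $v$. The members with $v-\chi<pa/2$ span a space which meets $s^pH^0(\delta pL)$ trivially. So a fixed positive proportion of the members have $v-\chi\ge pa/2$, and $e(\cL)<S_L(v)$.

Equality therefore forces $\chi=v$. By ampleness, for each component $C$ there is a section $s_C$ for which the minimum defining $\chi$ is attained only at $C$. Two distinct components would give $\chi(s_Cs_{C'})>\chi(s_C)+\chi(s_{C'})$, which is impossible for a valuation. Hence there is one component, and $\chi_C=v$ gives $v_C=v$.
\end{proof}

Let $X$ be the blow-up of the diagonal in $\PP^3\times\PP^3$, with exceptional divisor $E$. It is the variety of triples consisting of a line in $\PP^3$ and two points on it. Let $H_1,H_2$ be the hyperplane classes and $N=H_1+H_2-E$ the Pl\"ucker class. Positive combinations of these three classes are ample, and
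$$-K_X=2H_1+2H_2+2N .$$
The group $\GG={\rm PGL}_4$ has the two orbits $E$ and $X\setminus E$. So the invariant valuations are the multiples of $\ord_E$. By Theorem \ref{ana}, {\it every decomposition with $\beta(E)>0$ admits a coupled K\"ahler-Einstein metric}. (Criteria of this kind for manifolds with large symmetry groups appear in \cite{DH}.)

\begin{lem}\label{comp}
Let $L=(s-x)H_1+(s+x)H_2+rN$ with $|x|<s$ and $r>0$, and put $c=r+s$. Then
$$L^6=120\int_{|x|}^sy(c^2-y^2)^2dy,\qquad L^6S_L(E)=120\int_{|x|}^s(s-y)\,y\,(c^2-y^2)^2dy .$$
\end{lem}
\begin{proof}
With $y=s-t$ we have $L-tE=(y-x)H_1+(y+x)H_2+(c-y)N$. For $t\ge0$, this class is ample if $y>|x|$. Otherwise it has nonpositive degree on a covering family of curves, so it is not big.

The divisor $E$ is the variety of point-line flags, and both $H_j$ restrict to the same class $h$. Weyl's dimension formula gives $(ah+bN)^5=10ab^2(a+b)^2$ on $E$. Hence
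$$-\frac d{dt}(L-tE)^6=6(L-tE)^5\cdot E=120\,y(c^2-y^2)^2,$$
and both formulas follow by integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
We first construct the decomposition. We have $A(E)=1$, and Lemma \ref{comp} gives $S_{-K_X}(E)=\frac{26}{35}$. Put
$$M(x)=(2-\eta-x)H_1+(2-\eta+x)H_2+\eta N,\qquad|x|<\eta .$$
By the same lemma, $S_{M(x)}(E)\to\frac{38}{35}$ uniformly as $\eta\to0$. Fix a small rational $\eta>0$ with $S_{M(x)}(E)>1$ for all $|x|<\eta$.

The function $I(x)=M(x)^6S_{M(x)}(E)$ is a polynomial in $|x|$ whose cubic coefficient is $40c^4\ne0$. So it is not a polynomial in $x$, and one of its divided differences of order eight at rational points is nonzero. That is, there are rational $x_1,\dots,x_9\in(-\eta,\eta)$ and rational $a_1,\dots,a_9$ with
\begin{equation}\label{dd}
\sum a_jI(x_j)>0,\qquad\sum a_jQ(x_j)=0\ \text{ for all polynomials $Q$ of degree at most }7 .
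\end{equation}

Put $M_j=M(x_j)$ for $j\le9$, and
$$M_{10}=-K_X-\tfrac19(M_1+\dots+M_9),\qquad M_{11}=-K_X.$$
All these classes are ample. For $0<\sigma<1$, the weights $\lambda=(\frac\sigma9,\dots,\frac\sigma9,\sigma,1-\sigma)$ give a decomposition $L_j=\lambda_jM_j$. Its invariant $\beta_\lambda(E)$ is affine in $\sigma$ with rational coefficients. It is positive at $\sigma=0$ and negative at $\sigma=1$. Fix the rational $\sigma$ with $\beta_\lambda(E)=0$.

For small rational $\ep>0$ let $\lambda^\ep_j=\lambda_j-\ep a_jM_j^6$ for $j\le9$, and leave the last two weights unchanged. Since $M(x)^6M(x)$ has degree at most $7$ in $x$, these weights again give a decomposition of $-K_X$. Moreover
$$\beta_{\lambda^\ep}(E)=\ep\sum a_jI(x_j)>0.$$
So $\lambda^\ep$ admits a coupled K\"ahler-Einstein metric, and it is polystable by Proposition \ref{conv}. As in Section 5 it satisfies $(P_\TT)$, so $\beta_{\lambda^\ep}\ge0$ on $\Val$ by Lemma \ref{semi}. Letting $\ep\to0$, we get $\beta_\lambda\ge0$ on $\Val$.

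Next we show that a common total space cannot distinguish $\lambda$ from $\lambda^\ep$. Suppose that the closures $\cM_j$ of $M_j\times\CC^*$ are all relatively ample on one $\cX$. The closure $\cM(x)$ of $M(x)\times\CC^*$ is affine in $x$, so $\bar\cM(x)^7$ is a polynomial of degree at most $7$. By \eqref{dd},
\begin{equation}\label{same}
\sum_je(\lambda^\ep_j\cM_j)=\sum_je(\lambda_j\cM_j).
\end{equation}

We can now check that $\lambda$ is K-polystable. Let $(\cX,\cL_j)$ have a common total space, and let $v$ attain the minimum in Definition \ref{ps}. Adding multiples of $\cX_0$, we may assume $\phi_{\cL_j}(v)=0$ for all $j$. By Lemma \ref{irr},
$${\rm DF}\ge\Ding=A(v)-\sum e(\cL_j)\ge\beta_\lambda(v)\ge0 .$$
If ${\rm DF}=0$, the same lemma shows that $\cX_0$ is irreducible with valuation $v$. Hence $\cL_j=\lambda_j\cM_j$. By \eqref{same}, the tuple $(\cX,\lambda_j^\ep\cM_j)$ has Ding invariant at most $0$. Since $\lambda^\ep$ is polystable, $\cX$ is a product. Conversely, the invariant ${\rm DF}$ of a product changes sign when the one-parameter subgroup is inverted, so it vanishes.

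Finally, suppose that $\lambda$ admits a coupled K\"ahler-Einstein metric. The divisor $E$ is admissible, as one sees by adding to it a general $\QQ$-divisor in the ample class $-K_X-E=H_1+H_2+3N$. The tuple attached to $E$ by Lemma \ref{rees} has $\Ding\le\beta_\lambda(E)=0$. By Proposition \ref{conv} its total spaces all coincide. Then \eqref{same} gives $\beta_{\lambda^\ep}(E)=\beta_\lambda(E)=0$, a contradiction.
\end{proof}

\end{document}
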